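\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ub}{\mathbf{u}}
\newcommand{\vb}{\mathbf{v}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bsig}{\boldsymbol{\sigma}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
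\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}

\title{Suitable weak solutions of the general Ericksen--Leslie system and a squared logarithmic improvement of the Caffarelli--Kohn--Nirenberg theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the singular set of the three dimensional general Ericksen--Leslie system with Ginzburg--Landau approximation. First, we construct global suitable weak solutions for periodic data of finite energy, with or without Parodi's relation. We then prove that, wherever the director is bounded, the singular set of any suitable weak solution is null for the parabolic Hausdorff measure with gauge $r|\log r|^2$. This applies to the full Leslie stress in the absence of stretching. It also applies to the Navier--Stokes equations, for which the best gauge known to us was $r|\log r|$. When stretching destroys the maximum principle, we show that the singular set still has zero one-dimensional parabolic Hausdorff measure, for all admissible Leslie coefficients. Both results come from a lemma of Gehring type in which the reverse H\"older constant depends on the point and on the scale and may be unbounded.

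\smallskip
\noindent
{\bf AMS (MOS) subject classification:} 35B65, 35D30, 35Q30, 35Q35, 76A15.
\end{abstract}

\section{Introduction}

The theory of Ericksen and Leslie \cite{E61,Le68} describes a nematic liquid crystal by the velocity $\ub$ and pressure $P$ of an incompressible fluid, together with a director $\bd$ that records the mean orientation of the molecules. Following Lin and Liu \cite{LL00}, the constraint $|\bd|=1$ is commonly relaxed by the potential $W(\bd)=\frac1{4\varepsilon^2}(|\bd|^2-1)^2$, where $\varepsilon>0$ is fixed. In three dimensions this leads to the general Ericksen--Leslie (E--L) system
\begin{align}
\ub_t+(\ub\cdot\nabla)\ub+\nabla P&=-\nabla\cdot(\nabla\bd\odot\nabla\bd)+\nabla\cdot\bsig,\label{e1}\\
\nabla\cdot\ub&=0,\label{e2}\\
\bd_t+(\ub\cdot\nabla)\bd-\omega\bd+\frac{\lambda_2}{\lambda_1}A\bd&=-\frac1{\lambda_1}\big(\Delta\bd-\nabla_{\bd}W(\bd)\big).\label{e3}
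\end{align}
Here $A$ and $\omega$ are the symmetric and skew parts of $\nabla\ub=(\partial_ju_i)$, $(\nabla\bd\odot\nabla\bd)_{ij}=\partial_i\bd\cdot\partial_j\bd$, and $(\nabla\cdot\bsig)_i=\partial_j\sigma_{ij}$. With $\mathcal N=\bd_t+(\ub\cdot\nabla)\bd-\omega\bd$, the Leslie stress is
\[
\bsig=\mu_1(\bd\cdot A\bd)\,\bd\otimes\bd+\mu_2\mathcal N\otimes\bd+\mu_3\bd\otimes\mathcal N+\mu_4A+\mu_5A\bd\otimes\bd+\mu_6\bd\otimes A\bd .
\]

If $\lambda_2=0$, the flow only rotates the director and $|\bd|$ obeys a maximum principle. Global weak solutions in this case go back to \cite{LL00}. If $\lambda_2\ne0$, the flow also stretches $\bd$, and no bound in $L^\infty$ is available. Wu, Xu and Liu \cite{WXL} gave conditions on the coefficients under which the energy is still dissipated. Under these conditions Cavaterra, Rocca and Wu \cite{CRW} constructed global weak solutions and, assuming Parodi's relation, proved a blow-up criterion for classical solutions. Their results leave open how large the set $\Sigma$ of singular points of a weak solution can be.

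The choice $\bd\equiv0$ reduces \eqref{e1}--\eqref{e3} to the Navier--Stokes equations, so this question contains a classical one. Let $\cP_\theta$ be the parabolic Hausdorff measure with gauge $r|\log r|^\theta$. Building on work of Scheffer \cite{Sc77}, Caffarelli, Kohn and Nirenberg \cite{CKN} proved that $\cP_0(\Sigma)=0$ for suitable weak solutions of the Navier--Stokes equations. Scheffer's examples \cite{Sc87} show that the local energy inequality alone cannot lower the dimension below one, and later improvements have been logarithmic. Choe and Lewis \cite{CL} reached $\theta<3/44$, Choe and Yang \cite{CY15} reached $\theta<1/6$, and Lei and Ren \cite{LR} reached $\theta=1$. To our knowledge the last result is the best available.

Less is known for liquid crystals. Lin and Liu \cite{LL96} proved $\cP_0(\Sigma)=0$ for the simplest model, which has no rotation, no stretching and $\bsig=\mu_4A$. Du, Hu and Wang \cite{DHW} did the same for the co-rotational Beris--Edwards system. Both proofs rely on a maximum principle. Koch \cite{Ko} asked what can be proved without one, and obtained the dimension bound $9/2$ for the inequalities associated with the simplest model. Du and Wang \cite{DW} obtained the bound $15/7$ for a special family of coefficients with stretching and $\mu_1=0$.

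The first aim of this paper is to construct global suitable weak solutions of the full system (see Theorem \ref{exist}). The second and main aim is to estimate their singular set. We prove that
\[
\cP_2(\Sigma)=0\quad\text{wherever $\bd$ is bounded}
\]
(see Theorem \ref{main}). This covers the case $\lambda_2=0$ with the full Leslie stress, and it gains a whole logarithm over \cite{LR} for the Navier--Stokes equations themselves. With no assumption on $|\bd|$ we prove that $\cP_0(\Sigma)=0$ (see Theorem \ref{general}). Parodi's relation is not needed, and the quartic term in $\bsig$ is allowed.

We describe the idea informally. The local energy inequality gives a reverse H\"older inequality for the dissipation at the $j$-th dyadic scale. Its constant $\Lambda_j$ is comparable to the local Reynolds number, or to a power of the local size of $\bd$. In passing to the next scale, a fraction of order $1/\Lambda_j$ of the dissipation is therefore left behind. If $\Lambda_j$ is uniformly bounded, Gehring's lemma \cite{Ge} applies. This was used for the Navier--Stokes equations under scale-invariant hypotheses by Choe and Yang \cite{CY18} and by Barker \cite{Ba}. We have no such bound. However, at typical points of a set of positive $\cP_2$ measure, $\Lambda_j$ is $o(j)$ on average. Then $\sum_{i\le j}1/\Lambda_i$ outgrows every multiple of $\log j$, and too little dissipation is left to sustain a singularity. Lemma \ref{gehring} makes this accounting rigorous. The same lemma shows that an unbounded director grows too slowly to matter, outside a $\cP_0$-null set.

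\begin{remark}
The partial regularity theorems are local and concern interior points. Existence is proved in the periodic setting only. We do not obtain a logarithmic gain near points where $\bd$ is unbounded, and we do not know whether the exponent $2$ is optimal.
\end{remark}

\paragraph{Plan of the paper.} Section 2 fixes the notation and the hypotheses on the coefficients. In Section 3 we define suitable weak solutions and prove that they exist. Section 4 contains the local estimates, a regularity criterion, the lemma of Gehring type, and the proofs of the two partial regularity theorems.

\section{Preliminaries and assumptions}

We use the hypotheses of \cite{WXL,CRW}. Throughout the paper,
\[
\lambda_1=\mu_2-\mu_3<0,\qquad\lambda_2=\mu_5-\mu_6,\qquad\mu_1\ge0,\qquad\mu_4>0,\qquad\mu_5+\mu_6\ge0,
\]
and one of the following alternatives holds.
\begin{itemize}
\item \textbf{Case 1} (with Parodi's relation): $\mu_2+\mu_3=\mu_6-\mu_5$ and $\lambda_2^2\le-\lambda_1(\mu_5+\mu_6)$.
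\item \textbf{Case 2} (without Parodi's relation): $|\lambda_2-\mu_2-\mu_3|<2\sqrt{-\lambda_1}\sqrt{\mu_5+\mu_6}$.
\end{itemize}
Put $\gamma=-1/\lambda_1$, $\xi=-\lambda_2/\lambda_1$, $\kappa=\mu_5+\mu_6+(\mu_2+\mu_3)\xi$, and
\[
\bg=\nabla_\bd W(\bd),\qquad\bh=\Delta\bd-\bg,\qquad\bJ=\omega\bd+\xi A\bd+\gamma\bh .
\]
Equation \eqref{e3} says that $\mathcal N=\xi A\bd+\gamma\bh$. Hence
\begin{equation}\label{sigma}
\bsig=\mu_1(\bd\cdot A\bd)\,\bd\otimes\bd+\mu_4A+\tfrac\kappa2(A\bd\otimes\bd+\bd\otimes A\bd)+\gamma(\mu_2\bh\otimes\bd+\mu_3\bd\otimes\bh).
\end{equation}
With $\bS=\bsig-\nabla\bd\odot\nabla\bd-\ub\otimes\ub$, the system becomes
\begin{equation}\label{sys}
\ub_t+\nabla P=\nabla\cdot\bS,\qquad\nabla\cdot\ub=0,\qquad\bd_t+(\ub\cdot\nabla)\bd=\bJ .
\end{equation}
The dissipation density is
\begin{equation}\label{D}
\cD=\bsig:\nabla\ub+\bJ\cdot\bh=\mu_1(\bd\cdot A\bd)^2+\mu_4|A|^2+\kappa|A\bd|^2+\big(\gamma(\mu_2+\mu_3)+\xi\big)\bh\cdot A\bd+\gamma|\bh|^2 .
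\end{equation}
In Case 1 the mixed term vanishes and $\kappa\ge0$. In Case 2 the last three terms equal $(\mu_5+\mu_6)|A\bd|^2+(\mu_2+\mu_3-\lambda_2)\mathcal N\cdot A\bd-\lambda_1|\mathcal N|^2$, which is positive definite. Set $m=1$ if $\mu_1=0$ and $m=2$ if $\mu_1>0$. In both cases
\begin{equation}\label{coer}
\cD\ge c\big(|A|^2+|\bh|^2+\kappa|A\bd|^2+\mu_1(\bd\cdot A\bd)^2\big),\qquad|\bsig|\le C(1+|\bd|)^m\sqrt{\cD}.
\end{equation}

We write $\bU=(\ub,\nabla\bd)$, and $L^pL^q$ stands for $L^p_tL^q_x$. For $z=(x,t)$ let $|z|=|x|+|t|^{1/2}$ and $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. For $\theta\in\{0,2\}$,
\[
\cP_\theta(Z)=\lim_{\delta\to0}\ \inf\Big\{\sum_ir_i|\log r_i|^\theta:\ Z\subset\bigcup_iQ_{r_i}(z_i),\ r_i<\delta\Big\}.
\]
We need two classical facts. The first is Frostman's lemma. Its proof by nested cubes \cite[Theorem 8.8]{Ma} applies to parabolic cubes and to these gauges.

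\begin{lemma}\label{frost}
If $Z$ is compact and $\cP_\theta(Z)>0$, there is a finite measure $\nu\ne0$ supported in $Z$ with $\nu(Q_r(z))\le r|\log r|^\theta$ for all $z$ and all $r\le e^{-2}$.
\end{lemma}

The second is Carleson's embedding theorem \cite[Chapter II, Section 2]{St}.

\begin{lemma}\label{carl}
Let $r_j=8^{-j}r_0$. Suppose that the functions $\tau_j\ge0$ on $\RR^3$ satisfy $\sum_{j\ge i}\int_B\tau_j\le C_0|B|$ for every $i\ge0$ and every ball $B$ of radius $r_i$. Then, for $q>1$ and $f\ge0$,
\[
\sum_{j\ge0}\int\tau_j(x)\Big(r_j^{-3}\int_{B_{2r_j}(x)}f\Big)^qdx\le C(q)\,C_0\int f^q .
\]
\end{lemma}

\section{Existence of suitable weak solutions}

\begin{definition}\label{defsws} {\rm (Suitable weak solution).}
A triple $(\ub,\bd,P)$ is a suitable weak solution in an open set $\cO\subset\RR^3\times\RR$ if, locally in $\cO$,
\[
\bd,\,\bU\in L^\infty L^2,\qquad\nabla\bU,\,\sqrt\cD\in L^2L^2,\qquad P\in L^1L^1,
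\]
and if \eqref{sys} and the local energy inequality
\begin{equation}\label{lei}
\partial_t\tfrac12|\bU|^2+\nabla\cdot\Big[\big(\tfrac12|\bU|^2+P\big)\ub+(\nabla\bd\odot\nabla\bd-\bsig^T)\ub-(\nabla\bd)^T\bJ\Big]+\cD+\bJ\cdot\bg\le0
\end{equation}
hold in the sense of distributions. Here $((\nabla\bd)^T\bJ)_j=\partial_j\bd\cdot\bJ$. A point is regular if $\bU$ is essentially bounded near it. The set $\Sigma$ of the remaining points is the singular set.
\end{definition}

\begin{remark}\label{remNS}
Locally $\bd\in L^\infty L^6\cap L^{10}L^{10}$ and $\bS\in L^2L^{6/5}$. Since $\Delta P=\nabla\cdot\nabla\cdot\bS$, the pressure is locally the sum of a function in $L^2L^{6/5}$ and a spatially harmonic function in $L^1L^\infty$. So all terms in \eqref{lei} are integrable. For smooth solutions \eqref{lei} is an equality. To see this, multiply \eqref{e1} by $\ub$ and the gradient of \eqref{e3} by $\nabla\bd$; the terms $\pm(\nabla\bd\odot\nabla\bd):\nabla\ub$ cancel, and \eqref{D} applies.

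If $\bd\equiv0$, the identity $\nabla\cdot(A\ub)-|A|^2=\frac14\Delta|\ub|^2-\frac12|\nabla\ub|^2$ turns \eqref{lei} into the inequality of \cite{CKN}. Thus every suitable weak solution of the unforced Navier--Stokes equations is covered by Definition \ref{defsws}.
\end{remark}

On the torus, the total energy is $\mathcal E=\int_{\TT^3}\big(\frac12|\bU|^2+W(\bd)\big)dx$. The next theorem is proved in Subsection 3.2.

\begin{theorem}\label{exist} {\rm (Existence).}
Let $\ub_0\in L^2(\TT^3)$ be divergence free and let $\bd_0\in H^1(\TT^3)$. In both Case 1 and Case 2 there is a suitable weak solution in $\TT^3\times(0,\infty)$ with these initial data, such that $\mathcal E(t)+\int_0^t\int\cD\le\mathcal E(0)$ for a.e.\ $t$. If $\lambda_2=0$, then $|\bd|\le\max\{1,\|\bd_0\|_{L^\infty}\}$.
\end{theorem}

\subsection{\textit{A priori} estimates}

As in \cite{BdV}, we regularize by hyperviscosity, adding $\eta\Delta^3\ub$ with $\eta\in(0,1)$ to the right-hand side of \eqref{e1}. Consider a weak solution of this problem on $(0,T)$ that satisfies
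\begin{equation}\label{ener}
\mathcal E(t)+\int_0^t\!\!\int\big(\cD+\eta|\nabla^3\ub|^2\big)\le\mathcal E(0).
\end{equation}
The following bounds do not depend on $\eta$. The function $\bg$ is bounded in $L^\infty L^2$. By \eqref{coer} and Korn's inequality, $\bU$ is bounded in $L^\infty L^2\cap L^2H^1$, hence in $L^{10/3}L^{10/3}$, and $\bd$ is bounded in $L^{10}L^{10}$. It follows that $\bS$ and $P=\Delta^{-1}\nabla\cdot\nabla\cdot\bS$ are bounded in $L^2L^{6/5}$, and that $\ub_t,\bd_t$ are bounded in $L^2H^{-3}$.

To pass to the limit in $\bsig^T\ub$ and $P\ub$ we need more, namely
\begin{equation}\label{Ls}
\bS,\ P\ \text{ are bounded in }L^s(\TT^3\times(\tau,T))\ \text{ for some }s>\tfrac{10}7\text{ and every }\tau>0 .
\end{equation}
If $\mu_1=0$, this holds with $s=5/3$ by \eqref{coer}. Let $\mu_1>0$. The function $q=|\bd|^2$ satisfies
\begin{equation}\label{q}
q_t+\ub\cdot\nabla q-\gamma\Delta q=2\xi\,\bd\cdot A\bd-2\gamma|\nabla\bd|^2-2\gamma\varepsilon^{-2}(q-1)q ,
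\end{equation}
and the right-hand side is at most $R=C(1+\sqrt\cD)$. Multiply by $t\min\{q,k\}^3$ and put $Y=\sqrt t\min\{q,k\}^2$. The drift term vanishes upon integration, and we obtain
\[
\|Y\|_{L^\infty L^2}^2+\|\nabla Y\|_{L^2L^2}^2\le C\iint q^4+C\|R\|_{L^2L^2}\|Y\|_{L^3L^3}^{3/2}.
\]
The left-hand side controls $\|Y\|_{L^{10/3}L^{10/3}}^2$, so this norm is bounded independently of $k$. Hence $\bd$ is bounded in $L^{40/3}(\TT^3\times(\tau,T))$, and \eqref{Ls} holds with $s=20/13$.

If $\lambda_2=0$, multiply \eqref{q} instead by $\min\{(q-M^2)_+,1\}$, where $M=\max\{1,\|\bd_0\|_{L^\infty}\}$. This gives $|\bd|\le M$.

\subsection{Proof of Theorem \ref{exist}}

\textbf{Step 1. Approximation.} Let $\Pi_n$ be the projection on the Fourier modes $|k|\le n$ and let $\mathbb P$ be the Leray projection. Replace $\bh$ by $\bh_n=\Pi_n(\Delta\bd-\bg)$ in $\bJ$, $\bsig$ and $\cD$, and solve
\[
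\bd_t=\Pi_n\big(\bJ-(\ub\cdot\nabla)\bd\big),\qquad
\ub_t=\Pi_n\mathbb P\big(\nabla\cdot\bsig-(\ub\cdot\nabla)\ub-(\nabla\bd)^T\bh_n\big)+\eta\Delta^3\ub
\]
with projected initial data. Testing with $-\bh_n$ and $\ub$ gives equality in \eqref{ener}. So the solutions are global, and they obey the bounds on $\bU,\bd,\ub_t,\bd_t$ stated after \eqref{ener}.

\smallskip
\textbf{Step 2. The limit $n\to\infty$.} By the Aubin--Lions lemma, along a subsequence $\bU$ converges strongly in $L^pL^p$ for $p<10/3$, and $\bd$ does so for $p<10$. Each of $\bd\cdot A\bd$, $A\bd$, $A$ and $\bh_n$ is bounded in $L^2L^2$ if it occurs in \eqref{sigma}. Their weak limits are identified by the strong convergence of $\bd$. Since $(\nabla\bd)^T\bh$ differs from $\nabla\cdot(\nabla\bd\odot\nabla\bd)$ by a gradient, the limit solves the regularized problem. It satisfies \eqref{ener} by convexity.

For this solution $\ub\in L^2H^3$, $\ub_t\in L^2H^{-3}$ and $\bd_t\in L^2L^2$. We may therefore test the equations with $\varphi\ub$ and $-\nabla\cdot(\varphi\nabla\bd)$, where $\varphi\ge0$ is smooth and compactly supported in time. This gives \eqref{lei}, tested with $\varphi$, up to an error bounded by
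\[
C_\varphi\,\eta\,\|\nabla^3\ub\|_{L^2L^2}\|\ub\|_{L^2H^2}\le C_\varphi\,\eta^{1/4}.
\]

\textbf{Step 3. The limit $\eta\to0$.} The equations and \eqref{ener} pass to the limit as in Step 2. In \eqref{lei}, the cubic terms in $\bU$ converge strongly, and $\cD$ is weakly lower semicontinuous. The terms $\bsig^T\ub$ and $P\ub$ converge by \eqref{Ls}. The terms $(\nabla\bd)^T\bJ$ and $\bJ\cdot\bg$ are linear in $(\nabla\ub,\bh)$, with coefficients that are bounded in $L^{5/2}L^{5/2}$ and converge strongly in $L^2L^2$. The initial data are attained thanks to the bounds on $\ub_t$ and $\bd_t$. A diagonal argument in $T$ completes the proof.\qed

\section{Partial regularity}

In this section $(\ub,\bd,P)$ is any suitable weak solution in an open set $\cO$, and either Case 1 or Case 2 holds.

\begin{theorem}\label{main} {\rm (Bounded director).}
If $\bd\in L^\infty_{\rm loc}(\cO)$, then $\cP_2(\Sigma)=0$.
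\end{theorem}

\begin{theorem}\label{general} {\rm (Arbitrary director).}
In general, $\cP_0(\Sigma)=0$. Moreover, all spatial derivatives of $\ub$ and $\bd$ are locally bounded in $\cO\setminus\Sigma$.
\end{theorem}

\begin{corollary}
The singular set is null for the gauge $r|\log r|^2$ for
\begin{itemize}
\item[(i)] every suitable weak solution of the unforced three dimensional Navier--Stokes equations;
\item[(ii)] the solutions of Theorem \ref{exist} with $\lambda_2=0$ and $\bd_0\in L^\infty$.
\end{itemize}
In both cases the set of singular times is null for the Hausdorff measure with gauge $s^{1/2}|\log s|^2$.
\end{corollary}

The corollary follows from Theorem \ref{main}, Remark \ref{remNS} and Theorem \ref{exist}. For the last assertion, project the covering cylinders on the time axis.

\subsection{Local energy estimates}

Fix open sets $\cO'\Subset\cO''\Subset\cO$ and $r_0\le e^{-2}$ such that $Q_{2r_0}(z)\subset\cO''$ for all $z\in\cO'$. Let
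\[
F=|\nabla\ub|+|\nabla^2\bd|+\sqrt\cD\quad\text{in }\cO'',\qquad F=0\quad\text{elsewhere}.
\]
Then $F\in L^2(\RR^4)$. For $z\in\cO'$ and $j\ge0$ put $r_j=8^{-j}r_0$ and $Q_j=Q_{r_j}(z)=B_j\times I_j$. We write $(f)_j$ for the mean of $f$ over $B_j$, and $\|f\|_{p,j}=(|f|^p)_j^{1/p}$. The dissipation is measured by
\begin{equation}\label{ab}
a_j^2=\frac1{r_j}\iint_{Q_j}F^2,\qquad
\beta_j^2=r_j^2\int_{I_j}\|F\|_{\frac{12}7,j}^2\,dt,\qquad
b_j^2=r_j^2+\sum_{i\le j}\Big(\frac{r_j}{r_i}\Big)^2\beta_i^2 .
\end{equation}
Thus $\beta_j$ is a weaker version of $a_j$, and $b_j$ also remembers the larger scales. The oscillation of $\bU$ is measured by
\[
X_j=r_j^2\esssup_{I_j}\|\bU-(\bU)_j\|_{2,j}^2,\qquad
y_j^2=\int_{I_j}\|\bU-(\bU)_j\|_{4,j}^2\,dt,\qquad e_j^2=X_j+a_j^2 ,
\]
and the size of the solution by
\[
V_j=r_j\max_{i\le j}\esssup_{I_i}\|\bU\|_{2,i},\qquad M_j=\esssup_{I_j}|(\bd)_j|,\qquad K_j=1+\max_{i\le j}(M_i+V_i).
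\]
We treat two situations in parallel.
\begin{itemize}
\item[(B)] The director is bounded in $\cO''$. We set $\Gamma_j=1+V_j$.
\item[(G)] No bound is assumed. We set $\Gamma_j=K_j^m$.
\end{itemize}
Constants $C$ depend only on the coefficients and $\varepsilon$, and in (B) on the bound for $\bd$. Constants $C_*$ may also depend on the solution, $\cO''$ and $r_0$. No constant depends on $z\in\cO'$ or $j$.

The Sobolev--Poincar\'e inequality and the energy bounds give
\begin{equation}\label{el1}
y_j\le C\beta_j\le Ca_j,\qquad X_j\le V_j^2,\qquad\esssup_{I_j}\|\bd\|_{6,j}\le C(M_j+V_j),\qquad K_j\le C_*r_j^{-1/2}.
\end{equation}
An affine function has the same mean over concentric balls, so $M_{j+1}\le M_j+CX_j^{1/2}$. Comparing also the means of $\bU$, we find
\begin{equation}\label{el2}
\tfrac18V_j\le V_{j+1}\le\tfrac18V_j+CX_j^{1/2},\qquad K_j\le K_{j+1}\le K_j+CX_j^{1/2}.
\end{equation}

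\begin{lemma}\label{temp}
For $\zeta,\zeta'\in\cO'$ and $i\le j$ we have
$\Gamma_i(\zeta)\le C_*\big((r_i+|\zeta-\zeta'|)/r_j\big)^2\,\Gamma_j(\zeta')$.
\end{lemma}

\begin{proof}
Let $L=1+|\zeta-\zeta'|/r_i$ and $l\le i$. Either $Q_l(\zeta)\subset Q_n(\zeta')$ for some $0\le n\le l$ with $r_n\le CLr_l$, or $r_0\le CLr_l$. In the first case, bound the $L^2$ norm of $\bU$ and the $L^6$ norm of $\bd$ on $B_l(\zeta)$ by those on $B_n(\zeta')$. In the second case, use the energy bounds. We get
\[
V_i(\zeta)\le C_*L^{3/2}\frac{r_i}{r_j}\big(1+V_j(\zeta')\big),\qquad K_i(\zeta)\le C_*L^{1/2}K_j(\zeta'),
\]
and the claim follows.
\end{proof}

Let $\cR$ be the singular integral operator $\bS\mapsto\Delta^{-1}\nabla\cdot\nabla\cdot\bS$ on $\RR^3$, and put $\mathbf c_j=-(\ub)_j\otimes(\ub)_j-(\nabla\bd)_j\odot(\nabla\bd)_j$.

\begin{lemma}\label{press}
For a.e.\ $t\in I_j$ we have $P=P_j+H_j$ in $B_j$, where $P_j=\cR[(\bS-\mathbf c_j)1_{B_j}]$ and
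\[
\sup_{\frac12B_j}|\nabla^2H_j|\le C\sum_{i<j}r_i^{-2}\,\Gamma_i\|F\|_{\frac{12}7,i}+\pi_*(t),\qquad\int_{I_0}\pi_*\,dt\le C_* .
\]
\end{lemma}

\begin{proof}
The function $P-P_0$ is harmonic in $B_0$ and bounded in $L^1(Q_0)$. It contributes $\pi_*$. Next,
\[
P_i-P_{i+1}=\cR[(\bS-\mathbf c_i)1_{B_i\setminus B_{i+1}}]+\cR[(\mathbf c_{i+1}-\mathbf c_i)1_{B_{i+1}}].
\]
The last term is constant in $B_{i+1}$. The second derivatives of the other term are at most $Cr_i^{-2}\|\bS-\mathbf c_i\|_{1,i}$ in $\frac12B_{i+1}$. Finally, \eqref{coer}, \eqref{el1} and the H\"older and Poincar\'e inequalities give $\|\bS-\mathbf c_i\|_{1,i}\le C\Gamma_i\|F\|_{12/7,i}$.
\end{proof}

The next estimate is our reverse H\"older inequality. What matters is that it is linear in $\Gamma$. The use of time-dependent weighted means is borrowed from Giaquinta and Struwe \cite{GS}.

\begin{lemma}\label{cacc}
We have
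\begin{equation}\label{RH}
e_{j+1}^2\le Cy_j\sum_{i\le j}\Big(\frac{r_j}{r_i}\Big)^3\Gamma_i\beta_i+C_*r_j^2X_j^{1/2}+R_j .
\end{equation}
In {\rm (B)}, $R_j=Cr_j^4$. In {\rm (G)} we assume $a_j\le1$, and $R_j=Ca_j^2X_j+Cr_j^4K_j^8$.
\end{lemma}

\begin{proof}
Rescale $Q_j$ to the unit cylinder. Then $\bU$ is multiplied by $r_j$, while $P$, $F$ and $\bg$ are multiplied by $r_j^2$. In particular $|\bg|\le Cr_j^2(1+|\bd|)^3$. The quantities $a_j,\beta_j,y_j,X_j,V_j,K_j$ keep their values. Norms below are taken on the unit ball.

Fix a cutoff $\varphi(x)\ge0$ that equals $1$ in $B_{1/8}$ and is supported in $B_{1/2}$. Let $\bar\ub(t)$ and $\bG_k(t)$ be the means of $\ub$ and $\partial_k\bd$ with weight $\varphi$. They are absolutely continuous in time. Put
\[
\vb=\ub-\bar\ub,\qquad\bZ_k=\partial_k\bd-\bG_k,\qquad\tilde e=\tfrac12(|\vb|^2+|\bZ|^2).
\]
Then $\int\tilde e\varphi=\frac12\int|\bU|^2\varphi-\frac12(|\bar\ub|^2+|\bG|^2)\int\varphi$. We differentiate the first term by \eqref{lei} and the second by \eqref{sys}, and obtain
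\begin{multline}\label{rel}
\frac d{dt}\int\tilde e\varphi+\int(\cD+\bJ\cdot\bg)\varphi\\
\le\int\Big[\tilde e\,u_l+(P+\bG_k\cdot\bZ_k)v_l-\sigma_{kl}v_k+v_k\,\partial_k\bd\cdot\bZ_l-\bJ\cdot\bZ_l\Big]\partial_l\varphi .
\end{multline}
Here we used $\int\ub\cdot\nabla\varphi=0$. We also used $\int(\partial_k\bd\,\partial_l\varphi-\partial_l\bd\,\partial_k\varphi)=0$, which cancels the two terms containing both $\bar\ub$ and $\bG$. Since $\nabla\cdot\vb=0$ and $\int\vb\varphi=0$, we may subtract from $P$ any affine function of $x$.

We estimate the terms in turn. The three cubic terms on the right are bounded by $CV_j\|(\vb,\bZ)\|_4^2$. Since $\frac16+\frac7{12}=\frac34$, we have $\|\bJ\|_{4/3}\le C\Gamma_j\|F\|_{12/7}$. In (B), and in (G) with $m=1$, the same bound holds for $\bsig$ and $\bS-\mathbf c_j$, hence for $P_j$. These terms are paired with $\|(\vb,\bZ)\|_4$.

In (G) with $m=2$, let $\tilde\bd=\bd-(\bd)_j-(\nabla\bd)_jx$. Then
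\[
|\bd|\le CK_j+|\tilde\bd|,\qquad\|\tilde\bd\|_6\le CX_j^{1/2},\qquad\|\tilde\bd\|_\infty\le C\|F\|_2 .
\]
So $\bsig$ and $P_j$ each have an additional part whose $L^{6/5}$ norm is at most $CX_j\|F\|_2$. Pairing it with $\|\vb\|_6\le C\|F\|_2$ and integrating in time gives $Ca_j^2X_j$.

From $H_j$ we subtract its Taylor polynomial of degree one. By Lemma \ref{press}, its contribution after integration in time is at most
\[
Cy_j\sum_{i<j}(r_j/r_i)^3\Gamma_i\beta_i+C_*r_j^2X_j^{1/2}.
\]

On the left of \eqref{rel}, integration by parts and \eqref{coer} give
\[
\int F^2\varphi\le C\int(\cD+|\bg|^2)\varphi+C\|F\|_{12/7}\|(\vb,\bZ)\|_4 .
\]
Moreover $|\bJ\cdot\bg|\le Cr_j^2(1+|\bd|)^4F$. By Young's inequality, the terms containing $\bg$ cost $Cr_j^4\iint(1+|\bd|)^8$. In (B) this is at most $Cr_j^4$. In (G) it is at most $Cr_j^4(K_j^8+K_j^6a_j^2)$, by the bounds on $\tilde\bd$.

It remains to multiply \eqref{rel} by a cutoff in time and integrate. The cutoff produces a further term $Cy_j^2\le Cy_j\beta_j$.
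\end{proof}

\subsection{A regularity criterion}

Put $E_j=r_j^{3/2}\max\{1,\ \max_{i\le j}r_i^{-3/2}e_i\}$. The following criterion is proved by blow-up, in the spirit of \cite{Lin,SL}.

\begin{proposition}\label{eps}
For every $H\ge1$ there is $\epsilon_0>0$, depending also on the solution and on $r_0$, with the following property. Suppose that at $z\in\cO'$, for some $j$, we have $E_j+V_j\le\epsilon_0$ and, in situation {\rm (G)}, $K_j\le H$. Then $z$ is regular.
\end{proposition}

\begin{proof}
In (B) we may assume $|\bd|\le H$.

\smallskip
\textbf{Step 1. Blow-up.} We claim that the hypotheses, with a small $\epsilon_1(H)$ in place of $\epsilon_0$, imply
\begin{equation}\label{decay}
e_{j+1}\le8^{-3/2}E_j .
\end{equation}
If not, \eqref{decay} fails at points $z_n$ and levels $j_n$ with $\delta_n=E_{j_n}\to0$ and $V_{j_n}\to0$. Note that $r_{j_n}^2=o(\delta_n)$. At level $j_n-k$, with $R=8^k$, we have
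\[
e\le\delta_nR^{3/2},\qquad V\le RV_{j_n},\qquad M\le H,\qquad\Gamma\le C(H)(1+RV_{j_n}).
\]
Hence \eqref{RH} gives $e_{j_n+1}^2\le C(H)y_{j_n}\delta_n+o(\delta_n^2)$. We reach a contradiction once we show that $y_{j_n}=o(\delta_n)$ along a subsequence.

Rescale as in Lemma \ref{cacc}. On every fixed cylinder of $\RR^3\times\RR$ we have $\bU_n\to0$ in $L^\infty L^2$, and $\frac d{dt}\int\bd_n\varphi\to0$ in $L^1$. Thus, along a subsequence, $\bd_n$ converges locally in $L^\infty L^6$ to a constant $\bd_*$. The functions
\[
\vb_n=(\ub_n-\bar\ub_n)/\delta_n,\qquad\bZ_n=(\nabla\bd_n-\bG_n)/\delta_n
\]
are locally bounded in $L^\infty L^2\cap L^2H^1$. Let $\vb,\bZ$ be weak limits. Then
\begin{equation}\label{gr1}
\iint_{Q_R(0)}|\nabla\vb|^2+|\nabla\bZ|^2\le CR^4\qquad(R\ge1).
\end{equation}

Let $\pi_n$ be the rescaled pressure divided by $\delta_n$, minus its projection on affine functions over the unit ball. By Lemma \ref{press}, $\pi_n$ is locally the sum of a term bounded in $L^2L^{6/5}$ and a term tending to $0$ in $L^1L^\infty$. The same lemma shows that a weak limit $\pi$ satisfies, for $R=8^k$,
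\begin{equation}\label{gr2}
\int_{-R^2}^{R^2}\ \inf_{\ell\text{ affine}}\ R^{-3}\int_{B_{R/2}(0)}|\pi-\ell|\,dx\,dt\le C(H)R^{3/2}.
\end{equation}

Let $\bsig_*$ and $\bJ_*$ be obtained from $\bsig$ and $\bJ$ by substituting $(\bd_*,\nabla\vb,\nabla\cdot\bZ)$ for $(\bd,\nabla\ub,\bh)$. Then $\bsig_n/\delta_n\rightharpoonup\bsig_*$ and $\bJ_n/\delta_n\rightharpoonup\bJ_*$. For the $\mu_1$ term one first passes to the limit in $\bd_n\cdot A_n\bd_n/\delta_n$, which is bounded in $L^2L^2$. After division by $\delta_n$, the term $\bg_n$ tends to zero. So do the terms quadratic in $\bU_n$, modulo functions of $t$. Therefore
\begin{equation}\label{lim}
\partial_t\nabla\vb+\nabla^2\pi=\nabla\nabla\cdot\bsig_*,\qquad\nabla\cdot\vb=0,\qquad\partial_t\nabla\bZ=\nabla^2\bJ_*,\qquad\partial_k\bZ_l=\partial_l\bZ_k .
\end{equation}
The equations also bound $\partial_t\nabla\vb_n$ and $\partial_t\nabla\bZ_n$ locally in $L^1H^{-N}$ for some $N$. Since $\vb_n$ and $\bZ_n$ have zero weighted mean, the same is true of $\partial_t\vb_n$ and $\partial_t\bZ_n$. By Simon's compactness theorem \cite{SJ}, $(\vb_n,\bZ_n)\to(\vb,\bZ)$ strongly in $L^2L^4$ on every cylinder. It remains to show that $\vb=0$ and $\bZ=0$.

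\smallskip
\textbf{Step 2. A Liouville theorem.} Take the Fourier transform of \eqref{lim} in $(x,t)$, with dual variables $(k,\tau)$. On $\{k\ne0\}$ we may write $\hat\bZ_l=ik_l\hat{\mathbf f}$, and
\[
i\tau\hat\vb+ik\hat\pi=i\hat\bsig_*k,\qquad k\cdot\hat\vb=0,\qquad i\tau\hat{\mathbf f}=\hat\bJ_* .
\]
This square algebraic system is invertible for $k\neq0$. Indeed, multiply the first and third equations by the conjugates of $\hat\vb$ and $|k|^2\hat{\mathbf f}$, and take real parts. The Hermitian extension of the form \eqref{D} then vanishes, so \eqref{coer} gives $\hat\vb=\hat{\mathbf f}=0$, and then $\hat\pi=0$.

Hence the tempered distributions $\nabla\vb$, $\nabla\bZ$ and $\nabla^2\pi$ have Fourier support in $\{k=0\}$, so they are polynomials in $x$. By \eqref{gr1} the first two do not depend on $x$, and by \eqref{gr2} the third vanishes. Now \eqref{lim} shows that $\nabla\vb$ and $\nabla\bZ$ are constant in time, and \eqref{gr1} shows that they vanish. This proves \eqref{decay}.

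\smallskip
\textbf{Step 3. Iteration.} If $z'\in\cO'$ is close to $z$, then $Q_{i+1}(z')\subset Q_i(z)$ for $i\le j$. So the hypotheses hold at $z'$ and level $j+1$, with $C_*\epsilon_0$ and $C_*H$ in place of $\epsilon_0$ and $H$. Choose $\epsilon_0$ much smaller than $\epsilon_1(C_*H+1)$. By \eqref{decay}, \eqref{el2} and induction, the hypotheses of Step 1 persist at all later levels, and $E_{i+1}=8^{-3/2}E_i$. Thus $r_i^{-3/2}X_i^{1/2}$ is bounded, uniformly in $z'$. By \eqref{el2}, $V_i/r_i$ is bounded as well. Hence $\bU$ is bounded near $z$.
\end{proof}

\subsection{A lemma of Gehring type}

The following statement involves no differential equation. In it, $a_j,\beta_j,b_j$ are defined by \eqref{ab} for an arbitrary nonnegative $F\in L^2(\RR^4)$.

\begin{lemma}\label{gehring}
Let $\nu$ be a finite measure with compact support $Z$, such that $\nu(Q_r(z))\le r|\log r|^\theta$ for all $z$ and all $r\le e^{-2}$. Let $\Lambda_j:Z\to[1,\infty)$ satisfy, for $\zeta,\zeta'\in Z$ and $i\le j$,
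\begin{equation}\label{hyp}
a_j(\zeta)^2\le\Lambda_j(\zeta)\,b_j(\zeta)^2,\qquad
\Lambda_i(\zeta)\le C_0\Big(\frac{r_i+|\zeta-\zeta'|}{r_j}\Big)^2\Lambda_j(\zeta').
\end{equation}
Then there are constants $c\in(0,1)$ and $C_1$ with the following property. For $\nu$-a.e.\ $\zeta$ there is a nondecreasing sequence $N_j\ge1$, with $N_{j+1}\le65N_j$ and $r_jN_j\le C_1(1+j)^\theta$, such that
\begin{equation}\label{concl}
\sum_j\rho_j\,b_j(\zeta)^2<\infty,\qquad\text{where}\quad
\rho_j=\frac1{r_jN_j}\exp\Big(c\sum_{i=1}^j\frac{\log(N_i/N_{i-1})}{\Lambda_i(\zeta)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ may depend on $C_0$, $r_0$ and $\nu$, but not on the parameter $\alpha$ or the level $n$ introduced below.

\smallskip
\textbf{Step 1. The weights.} Let $k_j(z)=(1+|z|/r_j)^{-5}$ and define on $\RR^4$
\[
f_j=r_j^{-2}\,k_j*\nu,\qquad N_j=1+\sum_{i\le j}f_i,\qquad\tau_j=\frac{f_j}{N_j},\qquad
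\tilde\Lambda_j(z)=\inf_{\zeta'\in Z}\Big(1+\frac{|z-\zeta'|}{r_j}\Big)^2\Lambda_j(\zeta').
\]
The growth condition on $\nu$ gives $r_jN_j\le C(1+j)^\theta$. Since $f_j\le64f_{j-1}$, we have $N_j\le65N_{j-1}$, and therefore $\log(N_j/N_{j-1})\le65\tau_j$. Clearly $\tilde\Lambda_j\ge1$, and $\tilde\Lambda_j\le\Lambda_j$ on $Z$. By \eqref{hyp},
\begin{equation}\label{tl}
\tilde\Lambda_j(z)\ge C^{-1}(r_j/r_i)^2\Lambda_i(\zeta)\qquad\text{for }\zeta\in Z,\ z\in Q_i(\zeta),\ i\le j .
\end{equation}

For $0<\alpha\le\log\frac98$ put
\[
s_j=\alpha\,\frac{\tau_j}{\tilde\Lambda_j}\in[0,\alpha],\qquad w_j=\exp\Big(\sum_{i\le j}s_i\Big),\qquad\tilde\rho_j=\frac{w_j}{r_jN_j}.
\]
The logarithms of $f_j$, $N_j$ and $\tilde\Lambda_j$ are Lipschitz with constant $5/r_j$ for the distance $|z-z'|$. Hence $s_j$ is Lipschitz with constant $C/r_j$. Summing over the levels, we see that $w_i(z)$ and $N_i(z)$ are comparable to $w_i(\zeta)$ and $N_i(\zeta)$ whenever $z\in Q_i(\zeta)$. Also $w_{j+1}\le\frac98w_j$, so that $\tilde\rho_{j+1}\le9\tilde\rho_j$.

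On $Z$ we have $\tilde\rho_j\ge\rho_j$ with $c=\alpha/65$. It thus suffices to bound, for some $\alpha$ and uniformly in $n$, the finite quantity
\[
T_n=\sum_{j\le n}\int\tilde\rho_j\,b_j^2\,d\nu .
\]

\textbf{Step 2. A Carleson estimate.} Fix $t$ and a ball $B$ of radius $r_i$ with center $x_B$, and let $z_B=(x_B,t)$. For $j\ge i$,
\[
\int_Bk_j((x,t)-\zeta)\,dx\le Cr_j^3\,k_i(z_B-\zeta),\qquad\text{so}\qquad\int_Bf_j\,dx\le Cr_jr_i^2f_i(z_B).
\]
On $B\times\{t\}$ we have $N_j\ge f_i\ge C^{-1}f_i(z_B)$. Hence $\sum_{j\ge i}\int_B\tau_j\,dx\le C|B|$, and Lemma \ref{carl} applies at each time.

Let $f=(F^2w_n)^{6/7}$. For $j\le n$, the comparability of the weights gives
\[
\tilde\rho_j(\zeta)\beta_j(\zeta)^2\le Cr_j^{-2}\iint_{Q_j(\zeta)}\frac1{N_j(x,t)}\Big(r_j^{-3}\int_{B_{2r_j}(x)}f(\cdot,t)\Big)^{7/6}dx\,dt .
\]
Integrate in $\zeta$, and note that $r_j^{-2}\nu(Q_{r_j}(z))\le Cf_j(z)$. Lemma \ref{carl} then yields $\sum_{j\le n}\int\tilde\rho_j\beta_j^2\,d\nu\le C\iint F^2w_n$. Since $\tilde\rho_{j+1}\le9\tilde\rho_j$ and $9<64$, the memory terms in $b_j$ can be summed, and
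\begin{equation}\label{Tn}
T_n\le C+C\iint F^2w_n .
\end{equation}

\textbf{Step 3. Absorption.} We have $w_n\le1+\sum_{j\le n}s_jw_j$, and
\[
\iint F^2s_jw_j=\alpha\,r_j^{-2}\int\!\iint F^2\,\frac{w_j}{N_j\tilde\Lambda_j}\,k_j(z-\zeta)\,dz\,d\nu(\zeta).
\]
Split the inner integral into $Q_j(\zeta)$, the shells $Q_i(\zeta)\setminus Q_{i+1}(\zeta)$ for $0\le i<j$, and the complement of $Q_0(\zeta)$. On the piece with index $i\le j$ we have \eqref{tl} and
\[
k_j(z-\zeta)\le C(r_j/r_i)^5,\qquad w_j(z)\le C(\tfrac98)^{j-i}w_i(\zeta),\qquad N_j(z)\ge C^{-1}N_i(\zeta).
\]
So this piece contributes at most
\[
C\alpha\Big(\frac9{64}\Big)^{j-i}\int\tilde\rho_i\,\frac{a_i^2}{\Lambda_i}\,d\nu\le C\alpha\Big(\frac9{64}\Big)^{j-i}\int\tilde\rho_i\,b_i^2\,d\nu .
\]
The complement of $Q_0(\zeta)$ contributes at most $C(\frac98)^jr_j^3\|F\|_{L^2}^2$. Summing over $i\le j\le n$ gives
\[
\iint F^2w_n\le C\|F\|_{L^2}^2+C\alpha T_n .
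\]
For small $\alpha$, this and \eqref{Tn} bound $T_n$ independently of $n$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose that $\cP_2(\Sigma)>0$. Since $\Sigma$ is closed in $\cO$, some compact subset has positive measure. Choose $\cO'$ containing it, so that we are in situation (B), and let $\nu$ be given by Lemma \ref{frost} with $\theta=2$. We show that $\nu$-a.e.\ point is regular, which is absurd.

\smallskip
\textbf{Step 1. The reverse H\"older constant.} For $i\le j$ we have $V_i\le(r_i/r_j)V_j$ and $\beta_i\le(r_i/r_j)b_j$. So \eqref{RH} and \eqref{el1} give $e_{j+1}^2\le C_*(1+V_j)b_j^2$. As $V_j\le8V_{j+1}$, $b_j\le8b_{j+1}$ and $e_0\le C_*$, we obtain
\begin{equation}\label{RHB}
e_j^2\le\Lambda_jb_j^2,\qquad\Lambda_j=C_*(1+V_j).
\end{equation}
By Lemma \ref{temp}, the hypotheses \eqref{hyp} hold. Fix a point at which \eqref{concl} holds.

Since $\rho_j\ge C_1^{-1}(1+j)^{-2}$, the series $\sum b_j^2/(1+j)^2$ converges. By Kronecker's lemma, $\sum_{j\le n}b_j^2=o(n^2)$. From \eqref{el2}, \eqref{RHB} and Young's inequality we get
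\[
V_{j+1}\le\tfrac12V_j+C_*(1+b_j^2).
\]
Summing over $j$, we conclude that
\begin{equation}\label{avg}
\sum_{j\le n}\Lambda_j=o(n^2).
\end{equation}

\textbf{Step 2. Growth of the weights.} We claim that $\rho_j\ge j^4$ for infinitely many $j$. This is clear if $N_j\le r_j^{-1/2}$ infinitely often. Otherwise $r_j^{-1/2}<N_j\le C_1(1+j)^2/r_j$ for all large $j$, and so $\log(N_{4n}/N_n)\ge n$ for large $n$. Put $l_i=\log(N_i/N_{i-1})\in[0,5]$. By the Cauchy--Schwarz inequality and \eqref{avg},
\[
\sum_{n<i\le4n}\frac{l_i}{\Lambda_i}\ \ge\ \frac{\big(\sum_{n<i\le4n}l_i\big)^2}{\sum_{n<i\le4n}l_i\Lambda_i}\ \ge\ \frac{n^2}{5\sum_{i\le4n}\Lambda_i}\ \longrightarrow\ \infty .
\]
Add these estimates over $n=1,4,4^2,\dots$. It follows that the exponent in \eqref{concl}, divided by $\log j$, tends to infinity. This proves the claim.

\smallskip
\textbf{Step 3. Conclusion.} By Step 2 and \eqref{concl}, $j^2b_j\to0$ along a subsequence. By \eqref{avg}, $\Lambda_i\le j^2$ for all $i\le j$ when $j$ is large. Then \eqref{RHB} gives $(r_j/r_i)e_i\le jb_j$ for $i\le j$. Hence $E_j\le jb_j$, and by \eqref{el2},
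\[
V_j\le C_*r_j+C\sum_{i<j}\frac{r_j}{r_i}\,e_i\le C_*j^2b_j .
\]
Thus $E_j+V_j\to0$ along the subsequence, and the point is regular by Proposition \ref{eps}.\qed

\subsection{Proof of Theorem \ref{general}}

We now work in situation (G). Let $\delta\in(0,1)$ be a small number, depending only on the coefficients and $\varepsilon$. By the usual covering argument \cite{CKN}, the set of points where $\limsup_{r\to0}r^{-1}\iint_{Q_r}F^2>0$ is $\cP_0$-null. Suppose that $\cP_0(\Sigma)>0$. Then, for suitable $\cO'$ and $r_0$, there is a compact set $Z\subset\Sigma\cap\cO'$ with $\cP_0(Z)>0$ on which $a_j^2\le\delta$ for all $j\ge0$. Let $\nu$ be given by Lemma \ref{frost} with $\theta=0$. Again we show that $\nu$-a.e.\ point is regular.

\smallskip
\textbf{Step 1. The reverse H\"older constant.} On $Z$, \eqref{RH} and \eqref{el1} give
\[
e_{j+1}^2\le C\delta K_j^2+C\delta e_j^2+C_* .
\]
For small $\delta$ this yields $e_j^2\le C\delta K_j^2+C_*$. By \eqref{el2}, $K_{j+1}\le(1+C\sqrt\delta)K_j+C_*$, and so $K_j\le C_*r_j^{-1/4}$. Inserting this in \eqref{RH}, we find $e_{j+1}^2\le C_*K_j^mb_j^2+C\delta e_j^2$. Since $b_j\le8b_{j+1}$, induction gives, for small $\delta$,
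\begin{equation}\label{RHG}
e_j^2\le\Lambda_jb_j^2,\qquad\Lambda_j=C_*K_j^m .
\end{equation}
By Lemma \ref{temp}, Lemma \ref{gehring} applies. Fix a point at which \eqref{concl} holds. Now $\rho_j\ge C_1^{-1}$, so $\sum b_j^2<\infty$. If $K_j$ is bounded, then $e_j\to0$, hence $E_j+V_j\to0$, and the point is regular by Proposition \ref{eps}. It remains to exclude that $K_j\to\infty$.

\smallskip
\textbf{Step 2. The levels on which $K_j$ doubles.} Assume that $K_j\to\infty$. For large $j_0$ let $H=K_{j_0}$, and let $j_1$ be the first index with $K_{j_1}>2H$. The symbol $o(\cdot)$ refers to $j_0\to\infty$. For $j_0\le j<j_1$ we have $c/\Lambda_j\ge\alpha:=c/(C_*(2H)^m)$. Since $r_jN_j\le C_1$ and $\alpha\le1$,
\[
\rho_j\ge\frac1{r_jN_j}\Big(\frac{N_j}{N_{j_0}}\Big)^\alpha=(r_jN_j)^{\alpha-1}(r_jN_{j_0})^{-\alpha}\ge C_1^{-1}\Big(\frac{r_{j_0}}{r_j}\Big)^\alpha .
\]
The Cauchy--Schwarz inequality and \eqref{concl} give
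\begin{equation}\label{sumb}
\sum_{j_0\le j<j_1}b_j\le C_*\alpha^{-1/2}\Big(\sum_{j\ge j_0}\rho_jb_j^2\Big)^{1/2}=o(H^{m/2}).
\end{equation}
If $\mu_1=0$, then $m=1$. In this case \eqref{el2}, \eqref{RHG} and \eqref{sumb} yield
\[
K_{j_1}\le H+C_*H^{1/2}\sum_{j_0\le j<j_1}b_j=H+o(H),
\]
a contradiction.

\smallskip
\textbf{Step 3. The case $\mu_1>0$.} Here $m=2$, and \eqref{el2} is too crude. We use instead that the dissipation controls $\bd\cdot A\bd$, and hence the stretching of $|\bd|$. Note first that $X_j^{1/2}\le C_*K_jb_j$ and $b_j\to0$. By \eqref{el2}, $V_j/K_j\to0$ and $K_{j_1}\le3H$.

Let $Y_j=\int_{I_j}\|\bU\|_{2,j}^2\,dt$. For $t\in I_j$,
\[
\|\bU\|_{2,j}\le C_*+C\sum_{i\le j}\|\bU-(\bU)_i\|_{2,i}.
\]
The $L^2(I_j)$ norm of the $i$-th term is at most $C\min\{\beta_i,(r_j/r_i)X_i^{1/2}\}$. Bounding the minimum by the geometric mean and using \eqref{RHG}, we get
\begin{equation}\label{Y}
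Y_j\le C_*K_j\sum_{i\le j}(r_j/r_i)^{1/2}b_i^2,\qquad\text{hence}\qquad\sum_j\frac{Y_j}{K_j}<\infty .
\end{equation}

Put $\varrho=(1+|\bd|^2)^{1/2}$. Since $\bd\cdot\bJ=\xi\,\bd\cdot A\bd+\gamma\,\bd\cdot\bh$ and $\mu_1>0$, \eqref{coer} gives
\[
|\varrho_t|+|\nabla^2\varrho|\le C(F+|\bU|^2).
\]
Let $\varrho_j(t)$ be the mean of $\varrho$ over $B_j$, and let $\bar\varrho_j$ be the mean of $\varrho_j$ over $I_j$. The bound on $\varrho_t$ shows that the oscillation of $\varrho_j$ on $I_j$ is at most $C(\beta_j+Y_j)$. Affine functions have equal means over $B_j$ and $B_{j+1}$, so $|\varrho_{j+1}-\varrho_j|\le Cr_j^2\|\nabla^2\varrho\|_{1,j}$. Averaging this over $I_{j+1}$, we obtain
\[
|\bar\varrho_{j+1}-\bar\varrho_j|\le C(\beta_j+Y_j).
\]
Moreover $\bar\varrho_{j_0}\le1+M_{j_0}+CV_{j_0}\le H+o(H)$. By \eqref{sumb} and \eqref{Y}, for $j_0\le j\le j_1$,
\[
M_j\le\sup_{I_j}\varrho_j\le\bar\varrho_{j_0}+C\sum_{j_0\le i\le j_1}(\beta_i+Y_i)\le H+o(H).
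\]
Also $V_j=o(H)$ on this range. So $K_{j_1}\le H+o(H)$, again a contradiction. This proves that $\cP_0(\Sigma)=0$.

\smallskip
\textbf{Step 4. Smoothness in space.} Work in a cylinder where $\bU$, and hence $\bd$, is bounded. Suppose that $\bU\in L^2H^s$ locally for some integer $s\ge1$; this holds for $s=1$. Let $\partial$ be a spatial derivative of order $s$, and put $\vb=\partial\ub$, $\mathbf f=\partial\bd$. By the Gagliardo--Nirenberg--Moser inequalities,
\[
\vb_t+\nabla\partial P=\nabla\cdot(\bsig'+\mathbf R_1),\qquad\mathbf f_t=\bJ'+\mathbf R_2,\qquad\mathbf R_1,\mathbf R_2\in L^2L^2\ \text{locally}.
\]
Here $\bsig'$ and $\bJ'$ are $\bsig$ and $\bJ$ with $(\nabla\vb,\Delta\mathbf f)$ in place of $(\nabla\ub,\bh)$. Their coefficients are Lipschitz in $x$. By Friedrichs' commutator lemma, the system keeps its form after mollification in $x$, with remainders bounded in $L^2L^2$.

Test the mollified system with $\varphi^2\vb$ and $-\nabla\cdot(\varphi^2\nabla\mathbf f)$, where $\varphi$ is a cutoff. By \eqref{D}, \eqref{coer} and Korn's inequality, the principal terms control $\int\varphi^2(|\nabla\vb|^2+|\nabla^2\mathbf f|^2)$, up to lower order terms. Let $\chi$ be a cutoff equal to $1$ near the support of $\varphi$. On this support the pressure is $\cR[\chi(\bsig'+\mathbf R_1)]$ plus a harmonic function bounded in $L^1L^\infty$. Since $[\varphi,\cR]$ has order $-1$,
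\[
\|\varphi\,\cR[\chi\bsig']\|_{L^2}\le C\|\varphi\bsig'\|_{L^2}+C\|\chi\bsig'\|_{H^{-1}},
\]
and the last norm is controlled by the local $L^2$ norm of $(\vb,\nabla\mathbf f)$. Young's inequality now gives $\bU\in L^\infty H^s\cap L^2H^{s+1}$ locally. Induction on $s$ and Sobolev's embedding complete the proof.\qed

\begin{remark}
The gain over \cite{LR} comes from two separate steps. Step 2 in the proof of Lemma \ref{gehring} makes $b_j^2/(1+j)^\theta$ summable over the scales, and plays a role similar to the pigeonhole argument of \cite{LR}. Step 3 then converts the average bound \eqref{avg} into decay, although $\Lambda_j$ is unbounded. For an unbounded director, the estimate \eqref{sumb} is exactly what is needed to prevent $K_j$ from doubling, with no room to spare. This is why Theorem \ref{general} is stated for $\cP_0$.
\end{remark}

\end{document}
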